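\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem,booktabs}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\F}{\mathbb F}
\newcommand{\K}{\mathbb K}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\syn}{\mathrm{syn}}
\newcommand{\Enc}{\mathsf{Enc}}
\newcommand{\Dec}{\mathsf{Dec}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\polylog}{\operatorname{polylog}}
\newcommand{\ket}[1]{|#1\rangle}

\title{Worst-Case Noise at Polylogarithmic Cost:\\
Parallel Quantum Fault Tolerance against a\\ Constant Fraction of Adversarial Errors}
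\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that every quantum circuit of width $n$ and depth $T$ can be run on $N=n\cdot\polylog n$ qubits, in depth
$T\cdot\polylog n$, against an adversary that corrupts $\varepsilon N$ qubits of its choice after every layer. Here
$\varepsilon>0$ is an absolute constant, the adversary is adaptive and has a quantum memory, and the simulation is
exact. We assume an encoded input, ideal final decoding and a noiseless classical controller, which runs in
polynomial time. Breuckmann, Golowich and Vazirani (2026) tolerate $N^{1-o(1)}$ corruptions per layer with depth
overhead $n^{o(1)}$. A more recent scheme tolerates a constant fraction, but it is sequential, so its depth can exceed
that of the circuit by a factor of order $n$. We obtain the constant fraction together with polylogarithmic depth overhead.

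The construction carries the masked Reed--Solomon recursion of Park and Fan (2026) from zero-knowledge PCPs to
quantum circuits. At every node, a locator lemma charges the internal errors to proportionally many input and output
symbols. Over $O(\log\log n)$ levels this tolerates a $1/\polylog n$ fraction of errors. A gap amplification step, which
regroups wires by left and right multiplication in an expanding group, then raises the fraction to a constant.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Fault tolerance against an adversary}

The threshold theorem \cite{AB08} protects a quantum computation from a constant rate of random faults, at a
polylogarithmic cost in space and time. It gives each logical qubit a small code block of its own. An adversary who
chooses where the faults go simply destroys one block. Anshu, Breuckmann and Nguyen \cite{ABN24} proposed fault
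tolerance against such an adversary as a step towards the quantum PCP conjecture. The soundness of their
circuit-to-Hamiltonian map deteriorates with the depth of the circuit, so both the error fraction and the depth matter.
This leads to the following question.
\begin{quote}
Can every quantum circuit be protected, with polylogarithmic overhead in space and time, against an adversary that
corrupts a constant fraction of all qubits at every time step?
\end{quote}

Two recent papers give partial answers. Breuckmann, Golowich and Vazirani \cite{BGV26} use $N=\poly(n)$ qudits and depth
$T\cdot n^{o(1)}$, and tolerate $N^{1-o(1)}$ corruptions per step. The preprint \cite{FT26} reaches a constant fraction
with almost no extra qubits. Its depth is linear in the width plus the number of Toffoli gates, so a shallow circuit
becomes a deep one.

\subsection{Our results}

We answer the question in the model of \cite{FT26}: the input is encoded, the final decoding is ideal, and classical
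computation is noiseless. Logical circuits use the gates $H$, CNOT and CCZ, which are universal \cite{Aha03}.
Section~\ref{sec:defs} gives the definitions.

\begin{theorem}[main theorem]\label{thm:main}
There are absolute constants $\varepsilon>0$ and $C$ with the following property. For every $n\ge2$ there are an
integer $N$, an isometry $\Enc$ from $n$ to $N$ qubits and a channel $\Dec$ from $N$ to $n$ qubits such that every
circuit $U$ of width $n$ and depth $T\ge1$ has a physical circuit $\Gamma$ as follows.
\begin{enumerate}[label=(\roman*),nosep]
\item \emph{Space.} $\Gamma$ acts on $N\le Cn(\log n)^C$ qubits, ancillas included.
\item \emph{Time.} $\Gamma$ has at most $CT(\log n)^C$ layers of gates, each gate acting on at most three qubits.
\item \emph{Control.} The classical controller runs in time $\poly(n,T)$ and chooses only Pauli corrections.
\item \emph{Fault tolerance.} Let an adaptive adversary with a quantum memory act on at most $\varepsilon N$ qubits
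before the first layer and after every layer. Then $\Enc$, followed by the corrupted run of $\Gamma$, followed by
$\Dec$, is exactly the unitary channel $U$.
\end{enumerate}
\end{theorem}

\paragraph{Linear circuits that do not spread errors.} One fault in the usual circuit for a Reed--Solomon encoder can
corrupt most of the output. Our first tool removes this effect.

\begin{theorem}[locator recursion, informal; see Theorem~\ref{thm:rec}]\label{thm:intro-rec}
Evaluation and interpolation of polynomials on $n$ points of an affine subspace of a binary field have quantum
circuits of width $n\cdot\polylog n$ and depth $\polylog n$ in which any $w$ faults have the same effect as
errors on $w\cdot\polylog n$ input and output symbols.
\end{theorem}

\paragraph{Gap amplification.} Theorem~\ref{thm:intro-rec} leads to a scheme that tolerates a $1/\polylog n$ fraction
of errors. Our second tool almost takes the square root of that fraction.

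\begin{theorem}[gap amplification, informal; see Theorem~\ref{thm:amp}]\label{thm:intro-amp}
Consider a circuit whose qubits sit on the elements of a suitable group, $r$ to an element, and move by left and right
multiplication. It can be simulated by another circuit of this form, with overhead $\polylog r$, so that an error
fraction $\delta\ge r^{-\Omega(1)}$ in the new circuit causes a fraction $\delta^2\polylog r$ in the old one. The new circuit has
$\poly(1/\delta)$ qubits to an element.
\end{theorem}

\subsection{Comparison with previous work}

\begin{table}[ht]
\centering\small
\begin{tabular}{llll}
\toprule
work & width $N$ & depth & corruptions per layer\\\midrule
\cite{BGV26} & $\poly(n)$ & $T\cdot n^{o(1)}$ & $N^{1-o(1)}$\\
\cite{FT26} & $(1+\eta)n$ & $\eta^{-O(1)}(n+t)$ & $\eta^{O(1)}N$\\
\textbf{this paper} & $n\cdot\polylog n$ & $T\cdot\polylog n$ & $\Omega(N)$\\
\bottomrule
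\end{tabular}
\caption{Adversarial fault tolerance for a circuit of width $n$ and depth $T$ with $t$ Toffoli gates. The count $t$ can
be of order $nT$.}\label{tab:compare}
\end{table}

\noindent Theorem~\ref{thm:main} improves all three parameters of \cite{BGV26} in Table~\ref{tab:compare}. For a
circuit of polylogarithmic depth it replaces the depth bound of \cite{FT26}, which is at least $n$, by $\polylog n$.
The width of \cite{FT26} is better than ours, and their depth bound does not count Clifford gates.

\subsection{Why new ideas were needed}

\paragraph{From probes to faults.} Park and Fan \cite{PF26} build quasilinear zero-knowledge PCPs by adding a fresh
mask at each node of the Reed--Solomon recursion of \cite{BS08}. Their locator lemma charges $k$ probes at a node to
$O(k)$ input values. The recursion has $O(\log\log n)$ levels, so the total charge is $\polylog n$ per probe. This is
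the idea we use. In a CNOT circuit a phase error is a linear functional of the wires it touches, just as the information
gained by probes is. Thus phase errors stay few when probes can be charged to few inputs and outputs.

We cannot use their lemma itself. A quantum gadget must also correct bit errors, it must find its corrections
efficiently, and qubits call for characteristic two, which their incidence bound excludes. We therefore build a
different node and prove a different locator lemma.

\paragraph{From $1/\polylog n$ to a constant.} Concatenation does not help against an adversary, who can attack whole
blocks. It helps only if qubits from many blocks are stored together and cannot be attacked separately, as in
\cite{Bra87,AEL95}. But qubits stored in different places must meet to take part in a gate, and they are exposed on the
way. We need routes along which every qubit is always stored with many others, and along which two qubits of one block
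almost always have unrelated companions.

\subsection{Limitations and open questions}

\begin{itemize}[nosep]
\item \emph{Model.} The controller is noiseless, and its time is not counted in the depth. For this reason, among
others, Theorem~\ref{thm:main} does not give a quantum PCP.
\item \emph{Constants.} We have not computed $\varepsilon$ or $C$. The proof gives a very small $\varepsilon$ and a very large $C$.
\end{itemize}

\paragraph{Open questions.} (i)~Can the space overhead be made constant at polylogarithmic depth overhead?
(ii)~Can a constant fraction be tolerated when the controller is attacked too?

\subsection{Organisation}

Section~\ref{sec:overview} sketches the argument and Section~\ref{sec:defs} fixes the model. Section~\ref{sec:main}
gives the construction and derives Theorem~\ref{thm:main} from two statements, the locator lemma and gap
amplification. They are proved in Sections~\ref{sec:locator} and~\ref{sec:amp}. Section~\ref{sec:related} lists what is
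taken from earlier work.

\section{Technical overview}\label{sec:overview}

\subsection{One node}

View $P^3$ symbols as a cube. The linear maps we need factor into $O(1)$ pieces, each of which ignores one axis. We
encode the ignored axis in a quantum Reed--Solomon code and give one slice to each of $8P$ parties. The parties apply the
piece to their slices. They then encode a second axis with fresh masks, transpose the array among themselves, and decode
the first axis. Each party does work of the same kind on $O(P^2)$ symbols, so we recurse.

\subsection{Locating the errors}

The transposition is sent through relays. This confines its errors to a few whole rows and columns of the bivariate
array. Because of the masks, the controller cannot decode any column separately, but it learns a bivariate
syndrome. The locator lemma recovers a small set of rows and columns from the low-degree polynomials that annihilate this
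syndrome. A node then multiplies the number of errors only by a constant.

\subsection{From a polylogarithmic fraction to a constant}

Reed--Solomon codes multiply, so the recursion gives gadgets for arbitrary layers of gates. With these gadgets, qubits
can travel in \emph{cells} that fail only as a whole, at a price almost proportional to their size. We place the qubits on a
group and concatenate with a scheme of constant size that survives twelve faults. Cells are formed by multiplying
positions by expander generators, on the left or on the right. The two kinds commute, so a local operation turns
one kind into the other. Two cells of the same kind at unrelated places of a block fail almost independently. Any
thirteen faults include such a pair, and so the error fraction is squared.

\section{Definitions}\label{sec:defs}

Logarithms are to base two, and all implied constants are absolute.

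\subsection{Circuits and simulation}

\begin{definition}[circuits and branches]
A \emph{layer} applies gates $H$, CNOT, SWAP, CCZ and non-destructive one-qubit $Z$-measurements to disjoint sets of
qubits. It ends with a Pauli operator that the \emph{controller} computes from the outcomes so far. A \emph{circuit} is
a sequence of layers. A \emph{fault} is a one-qubit Pauli operator inserted before the first layer or after some layer.
A \emph{branch} is the linear operator obtained by fixing the faults and all measurement outcomes. In a circuit of width $N$, a
branch has \emph{rate} $\delta$ if it has at most $\delta N$ faults at each time.
\end{definition}

\begin{definition}[simulation]\label{def:sim}
Let $\Gamma,\Gamma'$ be circuits. Let $\Enc$ be an isometry from the qubits of $\Gamma$ to those of $\Gamma'$, and $\Dec$
an isometry from the qubits of $\Gamma'$ to those of $\Gamma$ and a junk register. We say that $\Gamma'$
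\emph{simulates $\Gamma$ at rates $(\delta',\delta)$} if, for every branch $B'$ of $\Gamma'$ of rate $\delta'$,
\[
\Dec\cdot B'\cdot\Enc\ \in\ \mathrm{span}\{B\otimes\ket\xi:\ B\text{ a branch of $\Gamma$ of rate }\delta,\ \xi\text{ a junk vector}\}.
\]
\end{definition}

\noindent By linearity, simulations at rates $(\delta'',\delta')$ and $(\delta',\delta)$ compose to one at rates $(\delta'',\delta)$.

\begin{lemma}[general adversaries]\label{lem:adv}
If $\Gamma'$ simulates a unitary circuit $U$ at rates $(\varepsilon,0)$, then it satisfies
Theorem~\ref{thm:main}(iv), with the junk traced out.
\end{lemma}
\begin{proof}
Purify the adversary, and fix the measurement outcomes and the sets it attacks. Each of its operations is a sum of Pauli
operators on at most $\varepsilon N$ qubits, tensored with operators on its memory. So the whole run is
$U\otimes\ket\xi$ for one vector $\xi$ of junk and memory. Summing over the fixed data gives a multiple of the channel
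$U$, and the multiple is $1$ because the trace is preserved.
\end{proof}

\subsection{Symbols, gadgets and loss}

Let $\F=\F_{2^\lambda}$, with a self-dual basis $e_1,\dots,e_\lambda$ over $\F_2$ \cite{SL80}. A \emph{symbol} consists of
$\lambda$ qubits with basis states $\ket x$, $x\in\F$; its $a$-th qubit holds $\Tr(e_ax)$. Write $\ket+$ for the uniform
superposition. An invertible $\F$-linear map $A$ acts on symbols by $\ket x\mapsto\ket{Ax}$. Conjugating by $H$ on all
qubits replaces $A$ by $A^{-\top}$.

A \emph{gadget} is a circuit with designated inputs and outputs. Its other qubits are reset before use and measured
after use, so they factor out of every branch. For gadgets without CCZ gates we use two standard facts. Both follow by
commuting Pauli operators to the end.
\begin{enumerate}[label=(C\arabic*),nosep]
\item A Pauli correction can be postponed, or applied retroactively, if the controller shifts the later outcomes accordingly.
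\item Every branch is a multiple of a Pauli operator times a fault-free branch.
\end{enumerate}

\begin{definition}[loss]
Consider an operation with outcomes $\mu$ and Kraus operators $K_\mu$; a unitary has a single outcome. A gadget without
CCZ gates implements it with \emph{loss} $L\ge1$ if every branch with $w$ faults is a multiple of $E'K_\mu E$. Here $\mu$ is
the outcome reported by the controller, and $E,E'$ are Pauli operators on at most $Lw$ symbols in total.
\end{definition}

\section{The construction and the main theorem}\label{sec:main}

\subsection{Roadmap and credits}

Section~\ref{sec:stair} defines a class of linear maps that is closed under the recursion.
Sections~\ref{sec:party}--\ref{sec:rec} build one node and iterate it, following the plan of \cite{PF26}.
Section~\ref{sec:cells} adds arbitrary gates, and Section~\ref{sec:final} proves the main theorem. Sharing a
share again is the method of \cite{BGW88}, used for quantum states in \cite{AB08,CGS02}.

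\subsection{Staircases and codes}\label{sec:stair}

An \emph{array with $k$ index bits} is an element of $\F^{\{0,1\}^k}=(\F^2)^{\otimes k}$.

\begin{definition}[staircases and programs]
Choose $e$ index bits, the \emph{control bits}, and a list $b_1,\dots,b_h$ of other index bits. For $1\le j\le l\le h$
let $A_{jl}$ be an invertible linear map that preserves each value of the control bits and, for each such value, acts only
on the tensor factors $b_j$ and $b_l$. A \emph{staircase} applies all the $A_{jl}$ in an order that extends the
componentwise order on pairs. A \emph{program of length $c$} is a product of $c$ staircases.
\end{definition}

\noindent Incomparable pairs have no entry in common, so the product does not depend on the order chosen.

Fix $\beta_1,\dots,\beta_\lambda\in\F$ independent over $\F_2$, and let $V_j$ be the $\F_2$-span of the first $j$ of them. The
polynomial $W_j=\prod_{v\in V_j}(X-v)$ is additive. For $i\in\{0,1\}^k$ put $X_i=\prod_{j\le k}W_{j-1}^{\,i_j}$. Its
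degree is $\sum_ji_j2^{j-1}$, so the $X_i$ form a basis of the polynomials of degree less than $2^k$ \cite{LCH14}.

\begin{lemma}\label{lem:stair}
\begin{enumerate}[label=(\alph*),nosep]
\item The inverse, the transpose and the entrywise square of a staircase are staircases.
\item If its list is cut into $d$ intervals, a staircase is a product of $d(d+1)/2$ staircases with the same control bits,
each of which uses at most two intervals.
\item For $\alpha\in\F$, the map from coefficients in the basis $(X_i)$ to values on $\alpha+V_k$ is a staircase.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) For the inverse and the transpose, reverse the list. Squaring is a field automorphism.
(b) Group the pairs $(j,l)$ by the pair of intervals containing them, and apply the groups in lexicographic order.
(c) At the point $\alpha+\sum_lt_l\beta_l$ the polynomial $W_{j-1}$ takes the value
\[
W_{j-1}(\alpha)+t_jW_{j-1}(\beta_j)+\sum_{l>j}t_lW_{j-1}(\beta_l).
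\]
For $j=k,\dots,1$ we change the meaning of index bit $j$ from $i_j$ to $t_j$. Let $(c_0,c_1)$ be two entries that
differ only in this bit. For $l=k,\dots,j+1$ add $t_lW_{j-1}(\beta_l)c_1$ to $c_0$; this acts on bits $l$ and $j$. Then
replace the pair by $\big(c_0+c_1W_{j-1}(\alpha+t_j\beta_j)\big)_{t_j=0,1}$, which is invertible since
$W_{j-1}(\beta_j)\ne0$. This is a staircase for the list $k,\dots,1$.
\end{proof}

We treat $O(1)$ \emph{registers} of $2^k$ symbols as one array with $k+O(1)$ index bits. A staircase applied to some of the
registers is then a program of length $O(1)$ with $O(1)$ more control bits. The same holds for adding one register to another.

\paragraph{The code $Q_P$.} Let $P=2^k$ with $k+4\le\lambda$, and let $D=\beta_{k+4}+V_{k+3}$. Then $|D|=8P$ and
$D\cap V_k=\emptyset$. The code $Q_P$ encodes $x\in\F^{V_k}$ as the uniform superposition of the words $f|_D$ with
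$\deg f<2P$ and $f|_{V_k}=x$. It is the CSS code of
\[
C_2=\{(W_kg)|_D:\deg g<P\}\ \subset\ C_1=\{f|_D:\deg f<2P\}.
\]
Both $C_1$ and $C_2^\perp$ are defined by checks $\sum_{x\in D}w_xx^jv_x=0$ for $j<r$, with all $w_x\ne0$, where $r=6P$ and
$r=P$ respectively. So $Q_P$ corrects errors on $P/2$ symbols in polynomial time.

To encode, append $P$ symbols in $\ket+$ (the mask) and $6P$ symbols in $\ket0$. Then interpolate on $V_k$ in each of the
eight parts, and evaluate on $D$. This is a program of length two. To \emph{decode}, invert the program, measure the
appended symbols in the $X$ and $Z$ bases respectively, and correct. If the block carries a Pauli error on more than $P/2$
symbols, decoding leaves some Pauli error on its data.

\subsection{Parties}\label{sec:party}

A \emph{linear operation} on $O(1)$ registers has four steps. It applies a program of length $O(1)$, measures and discards some
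registers (each in the $X$ or $Z$ basis), appends registers in $\ket0$ or $\ket+$, and applies a second such program. By (C1),
decoding some blocks, applying a staircase and encoding again is a linear operation followed by a Pauli correction.

\begin{lemma}[ancillas and measurements]\label{lem:party}
Consider a linear operation on registers of $s=2^k$ symbols, with $e$ control bits. There is a program of length $O(1)$,
with $k+O(1)$ index bits and $e+O(1)$ control bits, such that any gadget for it with loss $L$ becomes a gadget for the
operation, with loss $O(L)$, after adding $O(1)$ layers.
\end{lemma}
\begin{proof}
Let $A$ be evaluation on $V_{k+1}$. The words $A(y,0)$, $y\in\F^s$, form a Reed--Solomon code of length $2s$ that
corrects $s/2$ errors.

To measure a register $y$ in the $Z$ basis, the program takes $2s$ further symbols in $\ket0$ and adds $A(y,0)$ to them: it
applies $A^{-1}$ to them, adds $y$ to the lower half, and applies $A$. After the program these symbols are measured
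and decoded. The register $y$ is also measured, and that outcome is ignored.

To append a register in $\ket0$, the program takes $2s$ symbols in $\ket0$ and applies $A^{-1}$. It measures the upper half as
just described and uses the lower half as the register. Phase errors on these inputs do nothing, and a bit error $v$ turns
the state into $\ket{A^{-1}v}$. The upper half is the syndrome of $v$. So the controller finds $v$ if its weight is at most
$s/2$, and it corrects the lower half by (C1). For the $X$ basis and for $\ket+$, conjugate both devices by $H$.

Suppose there are $w$ faults. They amount to errors on at most $Lw$ inputs and outputs of the program. If $Lw\le s/2$, all
reported outcomes are right and all appended registers are clean. Only the errors on the true inputs and outputs
remain. Otherwise, move the errors on appended registers forward to the outputs, and move the errors in the reported outcomes
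back to the inputs. These have $O(s)=O(Lw)$ symbols.
\end{proof}

A \emph{party} is a linear operation implemented in this way.

\subsection{The exchange}

Let $M_1,M_2\in\{P,8P\}$. In an \emph{exchange}, each sender $i\in[M_1]$ has a message of $P$ symbols for each receiver
$j\in[M_2]$. There are $8P$ relays.
\begin{enumerate}[nosep]
\item Sender $i$ encodes each message with $Q_P$, obtaining symbols $(i,j,h)$ with $h\in[8P]$. For each $h$ it encodes the
symbols $(i,\cdot,h)$ with $Q_{M_2}$ and sends this block to relay $h$.
\item Relay $h$ decodes its blocks. For each $j$ it encodes $(\cdot,j,h)$ with $Q_{M_1}$ and sends this block to receiver $j$.
\item Receiver $j$ decodes its blocks, and then its messages.
\end{enumerate}

\begin{lemma}[errors lie on rows and columns]\label{lem:exch}
Suppose Pauli errors hit $W$ symbols of the transmitted blocks. Then one can \emph{mark} at most $8W/P^2$ senders and
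receivers so that the result is a Pauli error on the messages whose sender or receiver is marked.
\end{lemma}
\begin{proof}
At most $2W/P$ blocks carry more than $P/2$ errors; call them bad. Mark a sender or receiver if more than $P/4$ of its blocks
are bad. A message between two unmarked parties has at most $P/2$ wrong symbols, and these are corrected.
\end{proof}

\subsection{Resharing, and the locator lemma as used}

A \emph{$t$-cross} in $D\times D$ is a set $(I\times D)\cup(D\times J)$ with $|I|,|J|\le t$. For $E\in\F^{D\times D}$ let
$\syn_r(E)$ be the functional $g\mapsto\sum_{x,y}E(x,y)g(x,y)$ on the polynomials of degree less than $r$ in each variable.

\begin{theorem}[locator lemma; proved in Section~\ref{sec:locator}]\label{thm:loc}
Let $D\subseteq\F$, $t\ge1$ and $5t\le r\le|D|$. Suppose $E^1,\dots,E^q$ are supported on one unknown $t$-cross. From the
functionals $\syn_r(E^h)$ one can compute in polynomial time arrays with the same functionals that are supported on one
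$3t$-cross.
\end{theorem}

Now consider an array of $P^3$ symbols, with $P\ge32$, and put $t=P/32$. A \emph{digit} is a set of $\log P$ index bits. The
array is \emph{shared along} a digit $a$ if each of its $P^2$ lines in direction $a$ is encoded with $Q_P$, and party
$i\in D$ holds the $i$-th symbol of every block. If all parties apply the same invertible linear map to their symbols, this
applies the map to the data, since it commutes with the encoder and fixes the appended states. Each error stays with its party.

To \emph{reshare} from $a$ to a disjoint digit $a'$, each party $i$ encodes its symbols along $a'$. This gives symbols $(i,j,h)$,
where $i,j\in D$ and $h$ runs over the third digit. An exchange delivers them to new parties $j$. Party $j$ inverts the encoder along
$i$ and measures the $7P$ non-data symbols for each $h$, as in decoding. The corrections are chosen as in the next proof.

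\begin{lemma}[resharing]\label{lem:reshare}
Suppose the old sharing carries any Pauli error, and the exchange marks at most $t$ parties. Then the controller can correct so
that the array is shared along $a'$, with errors at no more than $7t$ parties. The data are unchanged, except for a Pauli error on the
data of those old blocks that had more than $7t$ errors.
\end{lemma}
\begin{proof}
Let $E^h\in\F^{D\times D}$ be the bit error of the exchange at index $h$. By Lemma~\ref{lem:exch} all $E^h$ lie on one
$t$-cross. Let $H_1$ be the check matrix of $C_1$ formed by the last $6P$ rows of the inverse encoder. Without $E^h$, every row $(i,\cdot,h)$
would be a superposition of words of $C_1$. So the matrix $Y^h$ of $Z$-outcomes satisfies
\[
Y^hH_1^\top=H_1E^hH_1^\top .
\]
After rescaling rows and columns by the weights $w_x$, this determines $\syn_{6P}(E^h)$. The controller runs
Theorem~\ref{thm:loc} and subtracts its output by (C1). What remains is an error $\Delta^h$ with $H_1\Delta^hH_1^\top=0$,
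supported on a $4t$-cross $(I\times D)\cup(D\times J)$ that does not depend on $h$.

Reduce each row of $\Delta^h$ modulo $C_1+\F^J$. The resulting vector-valued word is supported on $I$. It is killed by $H_1$,
because the rows of $H_1\Delta^h$ lie in $C_1$. Any $P$ columns of $H_1$ are independent, so this word is zero. Hence $\Delta^h$ is a sum of words of
$C_1$ on the rows in $I$ and of an error on the columns in $J$. A word of $C_1$ on row $i$ acts as an error on the symbols that
party $i$ encoded. The same argument treats phase errors, with the $X$-outcomes and $C_2^\perp$.

Both crosses can be taken to contain the marked $t$-cross. So the run now equals one with a perfect exchange, with further errors at $7t$ old
parties before it, and with errors at $7t$ new parties after it. Each row of outcomes is a measured block of $Q_P$ with at most $7t$
errors. Decoding these rows gives the exact syndrome of every old block. The controller decodes these syndromes and applies the
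corrections as logical Pauli operators of the new sharing. A block that had at most $7t$ errors now has at most $14t\le P/2$, so it is
corrected properly.
\end{proof}

\subsection{The recursion}\label{sec:rec}

\begin{theorem}[locator recursion]\label{thm:rec}
Let $k\ge2$ and $\lambda=O(k)$, with $\lambda-k$ at least a large constant. Every program of length $O(1)$ with $k$ index bits and $O(1)$
control bits has a gadget of width $2^kk^{O(1)}$, depth $k^{O(1)}$ and loss $k^{O(1)}$, whose controller runs in time $2^{O(k)}$. The
same holds for linear operations.
\end{theorem}
\begin{proof}
\emph{1. One node.} Suppose that $k$ is at least a large constant $k_0$ and that each staircase has $e\le k/6$ control bits. Adding at most
eleven idle index bits, with dummy symbols, we may assume $k=12\kappa$. Put $P=2^{4\kappa}$. By Lemma~\ref{lem:stair}(b) with
$d=12$, the program is a product of $q=O(1)$ pieces, each involving at most $2\kappa+e\le4\kappa$ bits. Choose digits
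$a_{-1},a_0,\dots,a_{q+1}$ such that consecutive digits are disjoint, the first three are pairwise disjoint, and $a_i$ avoids the
bits of the $i$-th piece. This is possible because a digit and a piece together occupy at most $8\kappa$ bits. The node works as follows.
\begin{enumerate}[label=(\roman*),nosep]
\item The input is held by $P$ parties indexed by $a_{-1}$. They encode along $a_0$ and run an exchange, after which the array is
shared along $a_0$.
\item For $i=1,\dots,q$, the parties reshare from $a_{i-1}$ to $a_i$ and apply the $i$-th piece.
\item An exchange sends the blocks to $P$ parties indexed by $a_{q+1}$, which decode them.
\end{enumerate}
All that a party or relay does between receiving and sending is one linear operation on $O(1)$ registers of $P^2$ symbols. It
contains at most one piece, so the length of its programs is bounded by an absolute constant. We implement it by
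Lemma~\ref{lem:party} and recursion.

\emph{2. The loss of a node.} Suppose the parties have loss $L$ and there are $w$ faults. These amount to errors on $W\le Lw$ symbols among
the inputs, the outputs and the transmitted blocks. If $8W/P^2>t$, then $P^3=O(Lw)$, and it suffices that the branch be a Pauli operator times the
program. This follows from (C2) and the case $w=0$. So assume $8W/P^2\le t$.

After (i), a block has at most $t$ errors unless it comes from a marked sender. By Lemma~\ref{lem:reshare}, the first resharing turns the
errors on the blocks of marked senders into errors on their data. No piece has been applied yet, so these count as input errors, on at most
$8W$ symbols. From then on the errors lie at no more than $7t$ parties, and each resharing preserves the data. In (iii) an
unmarked receiver sees at most $8t$ errors in each block and corrects them. The marked receivers hold at most $8W$ outputs. So the node
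has loss $O(L)$.

\emph{3. Iteration.} A node has $O(1)$ rounds, each with $O(P)$ parties on $O(P^2)$ symbols. So it multiplies the loss, the depth and the width
per symbol by $O(1)$. It replaces $k$ by $\frac23k+O(1)\le\frac34k$, and $e$ by $e+O(1)$. We stop when the number of index bits
drops below $\max(k_0,6e)$. This happens after $O(\log k)$ levels, where $k$ is the initial value, and the array then has $k^{O(1)}$ symbols. At that point we use any
CNOT circuit given by Gaussian elimination; its loss is at most the number of symbols. The controller makes $2^{O(k)}$ calls to
polynomial-time decoders. The last sentence of the theorem follows from Lemma~\ref{lem:party}.
\end{proof}

\subsection{Arbitrary gates on cells}\label{sec:cells}

\begin{definition}[networks]
Let $m$ and $c$ be powers of two with $\sqrt m\le c\le m$. An \emph{$(m,c)$-network} is a circuit with two kinds of partitions of its
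qubits. In each layer they are divided into \emph{groups} of $m$, $2m$ or $3m$ qubits, and each gate lies in one group. At each time
before, between or after the layers they are divided into \emph{cells} of $c$ qubits. Each cell lies in one group of each adjacent layer.
\end{definition}

\begin{theorem}[cell theorem]\label{thm:cell}
For $m$ at least a large constant there are $\Lambda=(\log m)^{O(1)}$ and a code for $c$ qubits with the following property. In an
$(m,c)$-network, each group can be replaced by a gadget of width $\Lambda m$ and depth $\Lambda$ that acts on encoded cells. Blocks may wait
between gadgets, and a fault on a waiting block may be counted with either adjacent gadget.

Let $\Enc$ encode the initial cells, and let $\Dec$ decode the final ones coherently. For every branch $B'$ of the new circuit, $\Dec\cdot B'\cdot\Enc$
is a linear combination of terms $B\otimes\ket\xi$, where $B$ is a branch of the network. In each term, all faults of $B$ lie in cells that are
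\emph{charged} to an adjacent gadget, and a gadget with $w$ faults is charged at most $\Lambda w/c$ cells.
\end{theorem}
\begin{proof}
Take $\lambda=\Theta(\log m)$ to be a sufficiently large power of two. Put $s=m/\lambda$ and $c'=c/\lambda$, and encode cells with $Q_{c'}$. The gadget
first decodes its input cells and encodes their contents in at most three blocks of $Q_s$. At the end it does the reverse for its output
cells. These are linear operations, which we implement by Theorem~\ref{thm:rec} with loss $L=(\log m)^{O(1)}$.

\emph{1. Instructions.} In between, the gadget keeps $O(1)$ registers encoded in $Q_s$. It can perform logical Pauli operators and the following instructions.
\begin{enumerate}[label=(I\arabic*),nosep]
\item Flip an index bit of a register, prepare a register in $\ket0$, or measure one in the $Z$ basis. These are linear operations.
\item Apply $H$ to all qubits of a register, or square all its symbols. To do so, apply the same map to every physical symbol. The data are then encoded in
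the image of $Q_s$ under this map. That code also corrects $s/2$ errors, and by Lemma~\ref{lem:stair}(a) its encoder is a program of length two. A linear
operation decodes it and encodes in $Q_s$.
\item For any constants $\gamma_v\in\F$, apply the phase $(-1)^{\sum_v\Tr(\gamma_vx_vy_v)}$ to two registers, or
$(-1)^{\sum_v\Tr(\gamma_vx_vy_vz_v)}$ to three. A product $f$ of two or three code polynomials has degree less than $|D|$. So
$\sum_v\gamma_vf(v)=\sum_{u\in D}\gamma'_uf(u)$ for suitable constants $\gamma'_u$, and the phase is applied separately at each $u\in D$ with $O(\lambda^3)$ gates.
\end{enumerate}

\emph{2. An arbitrary layer.} We have
\[
\Tr(e_ax)\Tr(e_{a'}y)\Tr(e_{a''}z)=\sum_{0\le i,j<\lambda}\Tr\big(e_ax\,(e_{a'}y)^{2^i}(e_{a''}z)^{2^j}\big).
\]
So (I2) and (I3) apply CCZ to qubits $a,a',a''$ of three registers, at any chosen set of positions. In the same way they give CZ, and hence CNOT and
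SWAP. The qubits of the registers form a hypercube of dimension $O(\log m)$. With a spare register and (I1), these swaps realise any matching along one
coordinate. By the Bene\v{s} network \cite{Ben64} they therefore realise any permutation.

To perform a layer, treat its gates in $O(1)$ batches of one kind each. Permute the operands to matching places in fresh registers, apply the gates, and permute
back. For $H$, apply (I2) to the whole fresh register, and discard its unused qubits afterwards. For measurements, copy the operands to a fresh register by CNOT and measure that
register. Finally arrange the qubits by output cell. The Pauli operator of the layer is applied to the encoded output. All this takes
$(\log m)^{O(1)}$ instructions.

\emph{3. Faults.} Call a gadget with $w$ faults \emph{failed} if $Lw>s/2$, and charge to it all of its at most $6m/c$ cells. In any other gadget, the faults amount to
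errors on at most $Lw$ symbols. Charge to it each input or output cell that receives more than $c'/4$ of them. For a suitable $\Lambda$ both charges are at most $\Lambda w/c$.

We claim that after each layer the operator so far is a linear combination of terms $E\cdot\Enc'\cdot B$. Here $\Enc'$ encodes the current cells, $B$ is a branch of the network with faults
only in charged cells, and $E$ is a Pauli operator with at most $c'/4$ errors on each cell not yet charged.

Consider a gadget that has not failed. An uncharged input cell has at most $c'/2$ errors and is decoded correctly. A charged one yields a Pauli error on its own
qubits. Inside the gadget, errors spread only within a position $u\in D$, so they occupy at most $Lw\le s/2$ positions. We expand them in Pauli operators after each use of (I3). Every
decoding of $Q_s$ therefore succeeds, and the layer is performed exactly, with the reported outcomes.

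Now consider a failed gadget. Any linear map from its logical inputs to its physical outputs is a sum of terms $E\cdot\Enc'\cdot M$, with $E$ a Pauli operator and $M$ a logical
operator. The Kraus operator $K$ of the layer for the reported outcomes is nonzero. So $M$ is a linear combination of operators $E_1KE_2$ with $E_1,E_2$ Pauli, and these are faults in
charged cells. This proves the claim, and applying $\Dec$ proves the theorem.
\end{proof}

\subsection{Gap amplification as used, and the main theorem}\label{sec:final}

\begin{definition}[circuits on a group]
Let $G$ be a finite group. A \emph{$G$-circuit with $r$ slots} has qubits $G\times[r]$ and two kinds of layers. In a \emph{local} layer each gate lies in one
fibre $\{g\}\times[r]$; the gates may depend on $g$. A \emph{shift} is given by $\alpha,\beta\in G$ and a set of slots, and moves $(g,\rho)$ to $(\alpha g\beta,\rho)$ for each $\rho$ in
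the set.
\end{definition}

\begin{theorem}[gap amplification; proved in Section~\ref{sec:amp}]\label{thm:amp}
There are constants $b,C_0$ such that the following holds for every sufficiently large integer $u$, with $K=2^{bu}$. Let $G=\SL_2(\Z/q)$ with $q\ge1$, and let $r\ge K^4$. Let $p$ be the least prime with
$|\SL_2(\Z/p)|\ge r/K^4$, and suppose $p\nmid q$. Then every $G$-circuit $\Gamma$ with $r$ slots is simulated by an $\SL_2(\Z/pq)$-circuit $\Gamma'$ at rates
\[
\big(\delta,\ (\log r)^{C_0}(\delta^2+4^{-u})\big)\qquad\text{for every }\delta .
\]
The circuit $\Gamma'$ has $r'$ slots, where $K^4\le r'\le K^4u^{C_0}$. The width grows by a factor of at most $u^{C_0}$, and the depth by at most $(\log r)^{C_0}$. The number $r'$ and the maps $\Enc,\Dec$
depend only on $q,r,u$. The new controller runs the old one once and does polynomial additional work.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
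By adding idle qubits we may assume that $n$ is a large power of two.

\emph{1. A polylogarithmic fraction.} View $U$ as an $(n,n)$-network with one group and one cell, and apply Theorem~\ref{thm:cell}. This gives a circuit $\Gamma_0$ of width $r_0=\Lambda n$ and depth $\Lambda T$. At
any rate below $1/(2\Lambda^3)$ each gadget has fewer than $n/\Lambda$ faults, so no cell is charged. Put $u_0=\lceil A\log\log n\rceil$ for a large constant $A$. Then $\Gamma_0$ simulates $U$ at rates
$(2^{-u_0},0)$. It is a circuit on the trivial group with $r_0$ slots.

\emph{2. Iteration.} Fix a large constant $u_*$. While $u_j>u_*$, apply Theorem~\ref{thm:amp} to $\Gamma_j$ with $u=u_j$, call the result $\Gamma_{j+1}$, and put $u_{j+1}=\lceil2u_j/3\rceil$. Write
$K_j,r_j,p_j$ for the parameters of this application. We have $r_0/K_0^4=n^{1+o(1)}$, and for $j\ge1$
\[
\log(r_j/K_j^4)=4b(u_{j-1}-u_j)+O(\log u_j)=2bu_j+O(\log u_j).
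\]
So $r_j\ge K_j^4$. By Bertrand's postulate $\log p_j=\frac13\log(r_j/K_j^4)+O(1)$, so the primes $p_j$ strictly decrease. Hence the hypotheses hold at every step.

\emph{3. Rates.} At rate $2^{-u_{j+1}}$ in $\Gamma_{j+1}$, the rate in $\Gamma_j$ is at most
\[
2(\log r_j)^{C_0}\,2^{-4u_j/3}\le2^{-u_j}.
\]
For $j=0$ this holds by the choice of $A$. For $j\ge1$ it holds because $\log r_j=O(u_j)$ and $u_j>u_*$. So the last circuit simulates $U$ at rates $(2^{-u_*},0)$. Every permutation is a product of two
involutions, so each shift can be replaced by two layers of SWAP gates. Lemma~\ref{lem:adv} now gives (iv) with $\varepsilon=2^{-u_*-1}$. The composed maps $\Enc$ and $\Dec$ depend only on $n$.

\emph{4. Cost.} There are $O(\log u_0)$ steps. The first multiplies the width and the depth by at most $\polylog n$. Each later step multiplies them by at most $u_0^{O(1)}$, and
$u_0^{O(\log u_0)}=O(\log n)$. This gives (i) and (ii). Each step adds polynomial work for the controller, which gives (iii).
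\end{proof}

\section{The locator lemma}\label{sec:locator}

\paragraph{Credits.} Passing a polynomial of low bidegree through the errors, and reading off rows and columns from it, is the method of Polishchuk and Spielman \cite{PS94}. It is also the method of
\cite{BV26,PF26}. Those papers treat arbitrary sparse sets, and the last two need an incidence bound for that purpose. Here Lemma~\ref{lem:exch} has already put the errors on a cross, and the task is to find one.

\begin{proof}[Proof of Theorem~\ref{thm:loc}]
Let the unknown cross be given by $I$ and $J$, enlarged so that $|I|=|J|=t$. Write $S^h=\syn_r(E^h)$. For $R\subseteq D$ let $\Pi_R$ be the monic polynomial with simple roots at the points of $R$.

\emph{Step 1 (the annihilators).} Let $\mathcal A$ be the space of polynomials $a(X,Y)$ of degree at most $t$ in each variable such that $S^h(ag)=0$ for all $h$ and all $g$ of degree less than $r-t$ in each
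variable. It is computable by linear algebra, and it contains $\Pi_I(X)\Pi_J(Y)$. So its set $Z\subseteq D\times D$ of common zeros lies on the cross. Put $Z_x=\{y:(x,y)\in Z\}$.

Call the row $x$ \emph{tame} if every polynomial in $Y$ of degree less than $r-t$ that vanishes on $Z_x$ lies in
\[
\mathrm{span}\{a(x,Y)g(Y):\ a\in\mathcal A,\ \deg g<r-2t\}.
\]
This can be tested by linear algebra. Define tame columns in the same way.

Every row $x\notin I$ is tame. Indeed, $Z_x\subseteq J$, and the span contains all multiples of $\Pi_J$ of degree less than $r-t$. For each $y\in J\setminus Z_x$ it also contains $a(x,Y)\Pi_{J\setminus\{y\}}(Y)$ for
some $a$ with $a(x,y)\ne0$. These polynomials span the required space. Likewise every column outside $J$ is tame.

\emph{Step 2 (tame rows of the cross).} Let $x\in I$ be tame. For $a\in\mathcal A$ and $\deg g<r-2t$, the functional $S^h$ vanishes on $a\cdot\Pi_{I\setminus\{x\}}(X)\Pi_J(Y)g(Y)$. On the cross this polynomial is supported on
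row $x$. By tameness,
\begin{equation}\label{eq:tame}
\sum_{y\in D}E^h(x,y)\,\Pi_J(y)\,\varphi(y)=0\qquad\text{whenever }\deg\varphi<r-t\text{ and }\varphi|_{Z_x}=0 .
\end{equation}
The symmetric statement holds for tame columns in $J$.

\emph{Step 3 (a first cross).} View $Z$ as a bipartite graph between rows and columns, and take a maximal matching. It has at most $2t$ edges, since $I$ and $J$ cover $Z$. Let $I_1$ consist of the matched rows and the rows
that are not tame, and define $J_1$ likewise. Each has at most $3t$ elements. Put
\[
T^h(g)=S^h\big(\Pi_{I_1}(X)\Pi_{J_1}(Y)\,g\big)\qquad(\deg_Xg<r-|I_1|,\ \deg_Yg<r-|J_1|).
\]
We claim that $T^h$ is a combination of evaluations at points of $(I\times J)\setminus(I_1\times J_1)$.

Split $E^h$ into its rows in $I$ and the remaining parts of its columns in $J$. A row in $I_1$ contributes nothing. A row $x\in I\setminus I_1$ is tame, and $Z_x\subseteq J_1$ by maximality of the matching. By \eqref{eq:tame}, the functional
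\[
\psi\mapsto\sum_yE^h(x,y)\Pi_{J_1}(y)\psi(y)\qquad(\deg\psi<r-|J_1|)
\]
vanishes on the multiples of $\Pi_J$. So it is a combination of evaluations on $J$. The columns are symmetric, as the column form of \eqref{eq:tame} does not involve the entries in the rows of $I$. This proves the claim.

\emph{Step 4 (the remaining points).} The points of the claim lie in at most $t$ rows and $t$ columns. We know $T^h$ in all degrees less than $r-3t$, and $r-3t\ge2t$. So Reed--Solomon syndrome decoding, first in $X$ and then in $Y$,
finds the points with nonzero coefficient. Add their rows to $I_1$ and their columns to $J_1$, for all $h$, and call the results $I'$ and $J'$. Only matched rows of $I'$ lie outside $I$, so $|I'|\le3t$, and likewise $|J'|\le3t$.

Each of these points has its row in $I'\setminus I_1$ or its column in $J'\setminus J_1$. Hence every $S^h$ vanishes on all multiples of $\Pi_{I'}(X)\Pi_{J'}(Y)$ in its domain. As $r\le|D|$, these are exactly the polynomials in the
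domain that vanish on the cross of $I'$ and $J'$. So each $S^h$ is a combination of evaluations on that cross, and Gaussian elimination finds the coefficients.
\end{proof}

\section{Gap amplification for fault tolerance}\label{sec:amp}

This section proves Theorem~\ref{thm:amp}. Put $G_1=\SL_2(\Z/p)$ and $G'=G\times G_1\cong\SL_2(\Z/pq)$. Let $\K$ be the field with $K$ elements, and let $\Omega$ be the group $G'\times\K^4$. By Bertrand's postulate,
$r\le|G_1|K^4=O(r)$.

\paragraph{Credits.} Alternating an amplification step with a composition step is Dinur's plan \cite{Din07}. The use of commuting left and right multiplications comes from the square complexes of \cite{DELLM22,PK22}.

\subsection{Two facts about groups}

\begin{fact}[Selberg's theorem; see {\cite[Ch.~4]{Lub94}}]\label{fact:selberg}
The Cayley graphs of the groups $\SL_2(\Z/m)$, $m\ge2$, for the four generators
$\left(\begin{smallmatrix}1&\pm1\\0&1\end{smallmatrix}\right)$, $\left(\begin{smallmatrix}1&0\\\pm1&1\end{smallmatrix}\right)$
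have spectral gap bounded below by a positive constant.
\end{fact}

Add four copies of the identity to these generators, and list all words of length $bu/3$, where $b$ is a large multiple of $3$. This gives a map $s:\K\to G'$ such that the operators
\begin{equation}\label{eq:mix}
f\mapsto\E_xf(s(x)\,\cdot\,)\quad\text{and}\quad f\mapsto\E_xf(\,\cdot\,s(x))\quad\text{have norm at most }2^{-u}\text{ on functions of mean zero.}
\end{equation}

\begin{fact}[{routing by matchings \cite{ACG94}}]\label{fact:route}
Let $\mathrm{rt}(X)$ be the least number of rounds in which every permutation of the vertices of a graph $X$ can be realised, where a round swaps the ends of the edges of a matching. Expanders of bounded degree on $M$ vertices have
$\mathrm{rt}=O(\log^2M)$. The $d$-cube has $\mathrm{rt}\le2d-1$. Cartesian products satisfy $\mathrm{rt}(X\times X')\le2\,\mathrm{rt}(X)+\mathrm{rt}(X')$.
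\end{fact}

\subsection{Four slots}

We first turn $\Gamma$ into an $\Omega$-circuit $\Gamma_1$ with four slots. Identify the slots of $\Gamma$ with distinct elements of $R=G_1\times\K^4$, so that $\Omega=G\times R$. Put the qubits of $\Gamma$ in slot~$1$. All other
qubits are spare and end up as junk.

Let $\tau$ be one of the $O(\log r)$ standard generators of $R$. To swap disjoint pairs $\{\omega,\omega\tau\}$ within a slot, swap the qubits at the positions $\omega$ into slot~$4$, shift that slot by $\tau$, swap at the positions
$\omega\tau$, shift back, and swap at the positions $\omega$. By Fact~\ref{fact:route}, $(\log r)^{O(1)}$ such steps permute each set $\{g\}\times R$ arbitrarily.

For a local layer of $\Gamma$, swap the second and third operands of the gates into slots $2$ and $3$. Permute these slots to bring the operands together, apply the gates, and undo the movement. For a shift of $\Gamma$, swap the affected qubits
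into slot~$4$, shift it, and swap back. Faults commute through swaps and shifts without spreading, and the width has grown by $O(1)$. So $\Gamma_1$ simulates $\Gamma$ at rates
\begin{equation}\label{eq:rate1}
\big(\eta,\ \eta(\log r)^{O(1)}\big)\qquad\text{for every }\eta.
\end{equation}
We append idle layers so that $\Gamma_1$ has even depth and its last layer is idle.

\subsection{Boxes}

Fix a constant $m_1$ so large that Theorem~\ref{thm:cell}, for $m=c=m_1$, has $12\Lambda<m_1$. Pad each qubit of $\Gamma_1$ with idle qubits to form a cell, and let each gate or idle qubit form a group. Apply
Theorem~\ref{thm:cell}. A gadget with at most twelve faults is charged no cell. A shift becomes a round of identity gadgets followed by a shift of whole blocks. The result is an $\Omega$-circuit with $O(1)$ slots.

We make its wiring the same at all positions. Replace each local layer by $O(1)$ layers, one for each partition of the slots into sets of size at most three. Each position performs its gates in the first partition that
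fits them and is idle in the others. Call the resulting circuit $\Gamma_2$. By padding, each layer of $\Gamma_1$ corresponds to exactly $T_0=O(1)$ layers of $\Gamma_2$. The first and last of these use the partition into singletons, and only the last can be a shift.

A \emph{junction} is a set of the partition in a given layer. A \emph{wire} is a slot at a given time between layers, or at the start or the end. A junction meets at most six wires. A wire carries one qubit for each $\omega\in\Omega$, and we index
these qubits by their positions before any shift on that wire.

For a layer of $\Gamma_1$ and a position $\omega$, the \emph{box} consists of the qubits of index $\omega$ on the wires leaving the corresponding $T_0$ layers. For the first layer we include the initial wires. A box is \emph{bad} if
at least thirteen of its wires carry a fault. By Theorem~\ref{thm:cell},
\begin{equation}\label{eq:rate2}
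\text{if at most a fraction $\eta$ of the boxes of each layer is bad, the resulting rate in $\Gamma_1$ is at most $2\eta$.}
\end{equation}

\subsection{Left and right cells}

Give each junction and each wire $v$ an element $\theta_v\in\K$. It is an injective function of three data: whether $v$ is a junction or a wire, its least slot, and its time modulo $2T_0$. This is possible because $K$ is large. Put
\[
\ell_v(z)=z_1+\theta_vz_2+\theta_v^2z_3+\theta_v^3z_4\qquad(z\in\K^4).
\]
Among the wires of a box and the junctions they meet, any four have linearly independent forms.

Let the wire $w$ run from junction $a$ to junction $a'$. It takes position $(g,z)$ to $(\alpha g\beta,z+\zeta)$, for some $\alpha,\beta\in G'$ and $\zeta\in\K^4$ that are trivial unless $w$ is shifted. For the qubit of index $(g,z)$ write
\[
x=\ell_a(z),\qquad y=\ell_w(z),\qquad x'=\ell_{a'}(z+\zeta).
\]
Insert three idle layers on every such wire. Define groups and cells as the sets of qubits that have the same label in the following table. At a junction, a group contains the qubits with that label in all its slots. In the idle layers, and for cells, each wire is treated separately.
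\begin{center}\small
\begin{tabular}{lll}
\toprule
stage & label & passage to the next group label\\\midrule
group at $a$ & $s(x)g$ & \\
\quad left cell of $(a,w)$ & $\big(s(x)g,\ y\big)$ & multiply by $s(y)$ on the right\\
first idle group & $s(x)g\,s(y)$ & \\
\quad right cell of $(a,w)$ & $\big(g\,s(y),\ x\big)$ & multiply by $s(x)^{-1}$ on the left\\
second idle group & $g\,s(y)$ & \\
\quad right cell of $(a',w)$ & $\big(g\,s(y),\ x'\big)$ & multiply by $s(x')\alpha$ on the left\\
third idle group & $s(x')\alpha g\,s(y)$ & \\
\quad left cell of $(a',w)$ & $\big(s(x')\alpha g,\ y\big)$ & multiply by $s(y)^{-1}\beta$ on the right\\
group at $a'$ & $s(x')\alpha g\beta$ & \\
\bottomrule
\end{tabular}
\end{center}
The last line is the first line for the junction $a'$, evaluated at the shifted position, so the definitions agree. Initial wires use only the last partition into cells, and final wires only the first.

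Each cell label determines the labels of the two adjacent groups. Given $z$, each label determines $g$. So a cell has $K^3$ qubits, and a group has $K^4$ qubits per slot. Thus we have a $(K^4,K^3)$-network. Let $\Gamma'$ be the circuit that
Theorem~\ref{thm:cell} makes from it, now with $\Lambda=u^{O(1)}$.

\paragraph{Layout.} Place the gadgets of the groups with label $h$ in the fibre over $h\in G'$. Store each cell in slots determined by its wire and the second entry of its label. By the last column of the table, all cells in the same slots
move by the same multiplication. It is a word of length $O(u)$ in the four generators and in the elements $\alpha,\beta$ of the wire. We apply these words letter by letter, which takes $O(u)$ shifts. So $\Gamma'$ is a $G'$-circuit with
$r'=K^4u^{O(1)}$ slots, a number which we fix as a function of $u$ by padding.

The bounds on the width, the depth and the controller follow. The first and last layers of $\Gamma_2$ are idle, and its depth is a multiple of $2T_0$. So the initial and final cells, and hence $\Enc$ and $\Dec$, depend only on $q,r,u$.

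\subsection{Counting bad boxes}

Take a branch of $\Gamma'$ of rate $\delta$, and one term of its expansion in Theorem~\ref{thm:cell}. A round of gadgets, with the adjacent shifts, has at most $\delta|G'|K^4u^{O(1)}$ faults. Each partition in the table has $|G'|K$ cells. So in each
partition the fraction of charged cells is at most
\[
\pi=\delta\,u^{O(1)}.
\]

\begin{lemma}[cells on the same side]\label{lem:mix}
Let $w\ne\tilde w$ be wires of the boxes of one layer, and let $a\ne\tilde a$ be junctions that they meet. The fraction of $\omega\in\Omega$ whose left cells of $(a,w)$ and $(\tilde a,\tilde w)$ are both charged is at most $\pi^2+4^{-u}$. The
same holds for right cells.
\end{lemma}
\begin{proof}
Let $f,\tilde f:G'\times\K\to\{0,1\}$ indicate the labels of the charged cells. For uniform $z$, the values of $\ell_a,\ell_w,\ell_{\tilde a},\ell_{\tilde w}$ are independent and uniform, and they remain so after adding constants. So for some $\alpha,\tilde\alpha\in G'$ the fraction is
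\[
\E_g\Big[\E_{x,y}f\big(s(x)\alpha g,y\big)\cdot\E_{\tilde x,\tilde y}\tilde f\big(s(\tilde x)\tilde\alpha g,\tilde y\big)\Big].
\]
Each factor is a function of $g$ with mean at most $\pi$. By \eqref{eq:mix}, it differs from its mean by a function of $L^2$-norm at most $2^{-u}$. The Cauchy--Schwarz inequality gives the bound. For right cells the factors have the form
$\E_{x,y}f(g\,s(y),x)$, and we use the second operator in \eqref{eq:mix}.
\end{proof}

A bad box has thirteen wires on each of which its qubit lies in a charged cell. Choose one such cell for each of these wires. Seven of them are on the same side. A junction meets at most six wires, so two of the seven belong to
different junctions. There are $O(1)$ choices for the two partitions, so by Lemma~\ref{lem:mix} the fraction of bad boxes in each layer is
\[
O(\pi^2+4^{-u})\le u^{O(1)}(\delta^2+4^{-u}).
\]
Since $u\le\log r$, \eqref{eq:rate2} and \eqref{eq:rate1} give the rates in Theorem~\ref{thm:amp}.\qed

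\section{Related work and credits}\label{sec:related}

\paragraph{Adversarial fault tolerance.} The closest results are \cite{BGV26,FT26}, and we use no theorem from either. Bafna, Nguyen and Zhang \cite{BNZ26} approach gap amplification for local Hamiltonians through fault-tolerant computation.
Fault-tolerant routing on high-dimensional expanders appears in the classical PCPs of \cite{BMVY25}.

\paragraph{Privacy and quantum codes.} Bafna and Vyas \cite{BV26} study private PCPs as a classical relaxation of the programme of \cite{ABN24}, using the correspondence between private encodings and quantum codes. Park and Fan \cite{PF26} build on their
argument to obtain a constant charge at every node of a masked recursion; they do not consider quantum circuits.

\paragraph{Credits.} Table~\ref{tab:credits} gives the origin of each borrowed ingredient. As far as we know, Theorems~\ref{thm:loc}, \ref{thm:rec}, \ref{thm:cell} and~\ref{thm:amp} are new.

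\begin{table}[ht]
\centering\small
\begin{tabular}{p{8.2cm}p{4cm}l}
\toprule
ingredient & source & use\\\midrule
masks at every node; constant charge per level of a Reed--Solomon recursion & \cite{PF26}, on \cite{BS08} & \S\ref{sec:rec}\\
bivariate error-locating polynomials & \cite{PS94,BV26,PF26} & \S\ref{sec:locator}\\
polynomial codes, packing, transversal CCZ & \cite{AB08,FY92,KT19} & \S\S\ref{sec:stair}, \ref{sec:cells}\\
resharing & \cite{BGW88,AB08,CGS02} & Lemma~\ref{lem:reshare}\\
additive Fourier transform & \cite{LCH14} & Lemma~\ref{lem:stair}\\
reducing link failures to party failures & cf.\ \cite{CGO12} & Lemma~\ref{lem:exch}\\
Bene\v{s} routing on packed data & \cite{Ben64,DIK10} & \S\ref{sec:cells}\\
analysis of concatenation by rectangles & \cite{AB08,AGP06} & \S\ref{sec:amp}\\
committees; distance and gap amplification & \cite{Bra87,AEL95,Din07} & \S\ref{sec:amp}\\
left and right multiplication & \cite{DELLM22,PK22} & \S\ref{sec:amp}\\
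expansion and routing (quoted without proof) & \cite{Lub94,ACG94} & Facts~\ref{fact:selberg}, \ref{fact:route}\\
\bottomrule
\end{tabular}
\caption{Credits.}\label{tab:credits}
\end{table}

\section*{AI methodology}
The results and the text were produced by an AI system. No human reader or proof assistant has verified them.

\end{document}
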